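\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\tJ}{\tilde J}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\hb}{\hat\beta}

\begin{document}

\begin{center}
{\Large\textbf{The optimal modulus of continuity in Zagier's continuity conjecture for the figure-eight knot}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $J(x)$ be the Kashaev invariant of the figure-eight knot at the root of unity $e^{2\pi i x}$. Zagier conjectured that $h(x)=\log(J(x)/J(1/x))$ extends continuously to all irrationals. Aistleitner and Hauke proved this, after earlier work of Aistleitner and Borda, but without a rate. We find the optimal rate. It is a H\"older estimate with the explicit exponent $\theta=0.79715\ldots$, it holds uniformly, and it is attained at the golden ratio. The main step is the sharp lower bound $J(p/q)\gg q^{3/2+\theta}$. We also determine the pointwise H\"older exponent of $h$ at every irrational, and show that $h$ has locally finite $\kappa$-variation exactly when $\kappa>1$.
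\end{abstract}

\section{Introduction and statement of results}

The colored Jones polynomial of the figure-eight knot $4_1$ gives rise to the function
\[
J(p/q)=\mathbf{J}_{4_1}(p/q)=\sum_{N=0}^{q-1}P_N(p/q)^2,\qquad P_N(x)=\prod_{n=1}^N|2\sin(\pi nx)|,
\]
on reduced fractions. The volume conjecture \cite{Ka}, which is elementary for this knot, says that
\begin{equation}\label{vol}
\log J(1/N)\sim vN,\qquad v=\frac{\mathrm{Vol}(4_1)}{2\pi}=2\int_0^{5/6}\log(2\sin\pi t)\,dt=0.323065947\ldots
\end{equation}
The function $J$ is even and has period $1$. To describe how it transforms under the rest of the modular group, Zagier \cite{ZA} introduced
\[
h(x)=\log\frac{J(x)}{J(1/x)},\qquad x\in\mathbb{Q}\setminus\{0\},
\]
and conjectured that $h$ has a limit at every irrational. Because $h(-x)=h(x)=-h(1/x)$, we may restrict to $(0,1]$. As in \cite{AB}, we remove the singularity at $0$ by setting
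\[
\psi(x)=h(x)-\frac vx+\frac32\log x .
\]

Aistleitner and Borda \cite{AB} proved the conjecture at irrationals with unbounded partial quotients, with an estimate that depends on the large partial quotients. Aistleitner and Hauke \cite[Theorem 1]{AH} settled the badly approximable case, and so the whole conjecture. Their theorem gives no rate of convergence. Our main result gives the best possible one. Put
\[
\phi=\frac{1+\sqrt5}{2},\qquad \lambda=\frac{\phi^{-1/2}+\sqrt{\phi^{-1}+4}}{2}=1.467556\ldots,\qquad
\theta=\frac{\log\lambda}{\log\phi}=0.797151\ldots
\]

\begin{thm}\label{main}
The function $h$ extends continuously to the irrationals, and there is an absolute constant $C$ such that for all real $0<x<y\le 1$,
\[
|\psi(x)-\psi(y)|\le C\left(y-x+q^{-2}\right)^{\theta},
\]
where $q$ is the least denominator of a rational in $[x,y]$. The exponent is optimal:
\begin{equation}\label{sharp}
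0<\limsup_{x\to1/\phi}\frac{|h(x)-h(1/\phi)|}{|x-1/\phi|^{\theta}}<\infty .
\end{equation}
\end{thm}

If $x\to\alpha\notin\mathbb{Q}$, then the least denominator between $x$ and $\alpha$ tends to infinity, so the estimate contains the theorem of \cite{AH}. We do not use that theorem. If $\alpha$ is badly approximable, then $q^{-2}\ll_\alpha|x-\alpha|$, and hence
\[
|h(x)-h(\alpha)|\ll_\alpha|x-\alpha|^\theta\qquad\text{as } x\to\alpha .
\]
Theorem \ref{main} also shows that $\psi$ is bounded, as conjectured in \cite{AB}. The exponent comes from the following extremal property of the Fibonacci numbers.

\begin{thm}\label{lower}
We have $J(p/q)\gg q^{3/2+\theta}$ for all reduced fractions $p/q$. If $p<q$ are consecutive Fibonacci numbers, then $J(p/q)\asymp q^{3/2+\theta}$.
\end{thm}

The last term of the sum gives the trivial bound $J(p/q)\ge q^2$, whereas $3/2+\theta=2.297\ldots$. Growth along the convergents of a quadratic irrational was studied in \cite{AB2}. For the golden ratio the rate is $\log(\phi^{3/2}\lambda)=1.105\ldots$ per convergent, in agreement with the numerical value $1.1$ reported in \cite{BD}. The number $\lambda^2$ was found by Garoufalidis, Radchenko and Wheeler \cite{GRW} as an eigenvalue of the quantum modular cocycle of $4_1$. The point of Theorem \ref{lower} is that no sequence of fractions gives slower growth.

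Zagier also expected $h$ to be in general not differentiable at irrationals. For an irrational $\alpha$, let $\sigma(\alpha)\in[0,\infty]$ be the supremum of all $\sigma$ for which $h(x)$ equals a polynomial plus $O(|x-\alpha|^\sigma)$ as $x\to\alpha$ through irrationals. Thus $h$ is not differentiable at $\alpha$ when $\sigma(\alpha)<1$.

\begin{thm}\label{point}
For every irrational $\alpha\in(0,1)$ with convergents $p_n/q_n$,
\[
\sigma(\alpha)=\liminf_{n\to\infty}\frac{\log\left(J(p_n/q_n)^2/q_n^3\right)}{\log(q_nq_{n+1})} .
\]
\end{thm}

Finally, let $\Var_\kappa f=\sup\sum_i|f(x_{i+1})-f(x_i)|^\kappa$, the supremum being taken over finite increasing sequences in the interval under consideration.

\begin{thm}\label{var}
For every $\kappa>1$ we have $\Var_\kappa\psi<\infty$ on $(0,1]$. On every open subinterval we have $\Var_1\psi=\infty$.
\end{thm}

It was asked in \cite{AH} how the continuity of $h$ relates to the matrix-valued cocycle of Garoufalidis and Zagier \cite{GZ}. Our proofs start from that point of view: formula \eqref{recip} below, which we prove directly, is a relation of the kind predicted in \cite{GZ}. Its coefficients are state integrals as in \cite{AK,GGMW}, and writing $J$ as a sum of residues goes back to Kashaev \cite{Ka}. Our further arguments rely on positivity, and we make no claim about other knots.

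\section{Preliminaries}

We write $\den(r)$ for the denominator of a rational $r$, and put
\[
\tJ(r)=J(r)/\den(r)^{3/2},\qquad e(z)=e^{2\pi iz}.
\]
Implied constants are absolute, except that they may depend on the order of a derivative and on a fixed point $\alpha$ or exponent $\sigma$, $\kappa$.

A \emph{word} is a tuple $\bk=(k_1,\dots,k_n)$ of positive integers. Its length is $|\bk|=n$, and $\bk|j$ is its initial segment of length $j$. Put
\[
\gamma_\bk(t)=[0;k_1,\dots,k_{n-1},k_n+t],\qquad I_\bk=\gamma_\bk((0,1]),\qquad q_\bk=\den(\gamma_\bk(0)),
\]
with $\gamma_\bk(t)=t$ for the empty word. The interval $I_\bk$ has length at most $q_\bk^{-2}$, and its endpoints have denominators at most $2q_\bk$. For $m\ge1$, the $m$-th derivatives of $\gamma_\bk$ and of its inverse are $O(q_\bk^{-2})$ and $O(q_\bk^{2m})$. The words with $x\in I_\bk$ form a chain of initial segments, along which $q_\bk$ at least doubles in two steps. For rational $x$ the chain ends with the word for which $x=\gamma_\bk(1)$.

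For $\tau\in\mathbb{C}\setminus(-\infty,0]$ let $F_\tau(z)=S_2(z\,|\,1,\tau)^{-2}$, where $S_2$ is the double sine function, a normalization of Faddeev's quantum dilogarithm. We recall its standard properties; see \cite{KK} and \cite[Appendix A]{AK}. Put
\[
c_\tau=\frac{1+\tau}2,\qquad \Lambda_\tau(z)=\frac1\tau\Big((z-c_\tau)^2-\frac{1+\tau^2}{12}\Big),\qquad \vartheta=\arg\tau .
\]
With $z=c_\tau-w$ we have, where the integrals converge (and for $\tau>0$ in the first formula),
\begin{align}
\log F_\tau(z)&=\int_0^\infty\Big(\frac{\sinh 2wt}{\sinh t\,\sinh\tau t}-\frac{2w}{\tau t}\Big)\frac{dt}t \label{int1}\\
&=\pm\pi i\Lambda_\tau(z)+\frac12\int_{e^{-i\vartheta/2}(\mathbb{R}\pm i0)}\frac{e^{2wt}\,dt}{t\sinh t\,\sinh\tau t}. \label{int2}
\end{align}
The function $F=F_\tau$ is meromorphic, with poles at $-m-n\tau$ and zeros at $1+\tau+m+n\tau$ ($m,n\ge0$). It satisfies
\begin{equation}\label{fe}
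\begin{gathered}
F(z+\tau)=4\sin^2(\pi z)F(z),\qquad F(z+1)=4\sin^2(\pi z/\tau)F(z),\\
F(z)F(1+\tau-z)=1,\qquad F(\tau)=\tau,\qquad F_{1/\tau}(z/\tau)=F_\tau(z).
\end{gathered}
\end{equation}
In closed sectors between the zeros and the poles we have $F(z)\sim e^{\mp\pi i\Lambda_\tau(z)}$ as $z\to\infty$, locally uniformly in $\tau$. The upper sign belongs to the side of $i\sqrt\tau$. For $\im\tau>0$,
\begin{equation}\label{prod}
F(z)=e^{-\pi i\Lambda_\tau(z)}\prod_{n\ge0}\Big(\frac{1-e((z-n-1)/\tau)}{1-e(z+n\tau)}\Big)^2 .
\end{equation}

For $|\vartheta|<3\pi/4$, let $\Gamma$ consist of the two rays from $c_\tau$ in the directions $\sqrt\tau e^{\pm5\pi i/8}$, oriented upwards. On $\Gamma$ the function $F$ has Gaussian decay. For real $\tau$ the vertex may be moved to any positive number. The state integrals
\[
A(\tau)=\frac1{i\sqrt\tau}\int_\Gamma F_\tau(z)\sin\frac{2\pi z}\tau\,dz,\qquad
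B(\tau)=\frac{\sqrt3}{2i\sqrt\tau}\int_\Gamma F_\tau(z)\,dz
\]
are holomorphic in $\tau$ and real for $\tau>0$, and $B(1/\tau)=B(\tau)$. Up to normalization, $B$ is the Andersen--Kashaev invariant of $4_1$. By the symmetry we may write
\[
\beta(\tau):=e^{v(\tau+1/\tau)}B(\tau)=\hb(s),\qquad s=\tau+1/\tau,
\]
where $\hb$ is holomorphic on the closed half-plane $\re s\ge0$.

\section{The heuristic picture}

This section only explains the plan. By \eqref{fe}, the single function $F_x$ produces the products $P_N$ both for $x$ and for $1/x$. This leads to a recursion which, for $c=a+b$, expresses $\tJ(a/c)$ through $\tJ(a/b)$ and $\tJ(b/a)$. Its coefficients are values of $B$, and they are positive. Iterating it along the Euclidean algorithm turns $e^{h}$ into a continued fraction with positive smooth entries and with denominators of size $\tJ(p_n/q_n)$. So the partial quotients of $x$ after the $n$-th make $h$ deviate from a smooth function by about $\tJ(p_n/q_n)^{-2}$.

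It remains to find how slowly $\tJ$ can grow. The recursion expresses $\tJ(a/c)/c^\theta$ as a combination of its two predecessors. The sum of the two weights is $1$ when $b/a=\phi$. It is larger for $b/a>\phi$, but smaller for $b/a<\phi$. However, each losing step comes directly after a gaining step, and the gain turns out to pay for the loss. The losses are below two percent, so we need to know $B$ accurately. We obtain this accuracy by combining five values of $B$, known in closed form, with a rough bound in a half-plane.

\section{Proof of the theorems}

We first state three lemmas on $B$ and deduce the theorems from them. The lemmas are proved in Section \ref{tech}.

\subsection{A three-term recursion}

\begin{lem}\label{analytic}
We have $|\hb(s)|\le\frac23|s+3|^{1/2}$ for $\re s\ge0$. The function $\beta$ extends to a $C^\infty$ function on $[0,1]$ with $\beta(0)=3^{1/4}/2$.
\end{lem}

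\begin{lem}\label{three}
The function $B$ is positive on $(0,\infty)$, and $B(\phi^2)=\phi^{-1/2}B(\phi)$. For coprime $a,b\ge1$ and $c=a+b$,
\[
B(a/b)\,\tJ(a/c)=\Big(B(a/c)\,\tJ(a/b)+B(b/c)\,\tJ(b/a)\Big)e^{O(c^{-2})}.
\]
\end{lem}

Put $j(r)=\tJ(r)/\den(r)^\theta$ and $y=b/a$. Then the recursion reads
\begin{equation}\label{jrec}
j(a/c)=\big(U(y)\,j(a/b)+V(y)\,j(b/a)\big)e^{O(c^{-2})},
\end{equation}
where
\[
U(y)=\frac{B(1+y)}{B(y)}\Big(\frac y{1+y}\Big)^\theta,\qquad V(y)=\frac{B(1+1/y)}{B(y)}(1+y)^{-\theta}.
\]
By the choice of $\lambda$ we have $U(\phi)+V(\phi)=\phi^{-1/2}\lambda^{-1}+\lambda^{-2}=1$.

\begin{lem}\label{weights}
For $y\ge\phi$ we have $U(y)+V(y)\ge1+0.101\,(1/\phi-1/y)$. For $1\le y\le\phi$ we have $U(y)+V(y)\ge1-0.0492\,(\phi-y)$ and $U(y)\ge0.49$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{lower} assuming Lemmas \ref{three} and \ref{weights}]
Let $m_c>0$ be the minimum of $j$ over the rationals with denominator at most $c$. Let $c\ge3$ and $m=m_{c-1}$. Since $j$ is even and periodic, it suffices to consider $a/c$ with $a<b=c-a$.

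If $y\ge\phi$, then \eqref{jrec} gives $j(a/c)\ge me^{O(c^{-2})}$. If $1<y<\phi$, we first apply \eqref{jrec} to the pair $(b-a,a)$. Its ratio is $y'=1/(y-1)>\phi$, and $1/\phi-1/y'=\phi-y$. Since $b>c/2$,
\[
j(a/b)=j((b-a)/b)\ge m\big(1+0.101(\phi-y)\big)e^{O(c^{-2})}.
\]
Inserting this in \eqref{jrec} gives
\[
j(a/c)\ge m\big(1+(0.49\cdot0.101-0.0492)(\phi-y)\big)e^{O(c^{-2})}\ge me^{O(c^{-2})}.
\]
So $m_c\ge m_{c-1}e^{O(c^{-2})}$ in both cases, and $\inf m_c>0$.

If $a,b,c$ are consecutive Fibonacci numbers, then $y=\phi+O(c^{-2})$. Hence
\[
j(b/c)\le e^{O(c^{-2})}\max\{j(a/b),\,j((b-a)/a)\},
\]
and $j$ is bounded on these fractions.
\end{proof}

\subsection{Expanding $h$ into smooth pieces}

For rational $x>0$ and for a word $\bk$ put
\[
Y(x)=\frac{e^{\psi(x)+vx}}{\beta(x)}=\frac{\tJ(x)}{\tJ(1/x)}\,\frac{e^{v(x-1/x)}}{\beta(x)},\qquad
\delta(\bk)=\tJ(\gamma_\bk(1))^{-2}.
\]
Then $Y(1/x)=1/(\beta(x)^2Y(x))$, and Lemma \ref{three} becomes
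\begin{equation}\label{Yrec}
Y\Big(\frac1{y+1}\Big)=\Big(e^{-2v}\,Y\Big(\frac1y\Big)+\rho(y)\Big)e^{O(c^{-2})},\qquad
\rho(y)=\frac{e^{-v-2vy/(1+y)}\,\beta\big(\frac y{1+y}\big)}{\beta(y)\beta(1+y)} .
\end{equation}
By Lemmas \ref{analytic} and \ref{three}, $\rho$ is smooth and positive on the arc $[0,\infty]$ of the projective line. Extend it to a smooth positive function on the whole projective line, and set
\[
T(y)=\sum_{i\ge1}e^{-2v(i-1)}\rho(y-i),\qquad S(x)=T(1/x).
\]
Each derivative of $x\mapsto\rho(1/x-i)$ is bounded by a power of $i$, so $S$ is smooth and positive on $[0,1]$. For $k\ge1$, $t\in[0,1]$ and $\xi>0$ let
\[
S_k(t)=\sum_{i=0}^{k-1}e^{-2v(k-1-i)}\rho(t+i)=T(k+t)-e^{-2vk}T(t),\qquad
\Phi_k(t,\xi)=S_k(t)+\frac{e^{-2vk}}{\beta(t)^2\xi}.
\]
Uniformly in $k$, we have $S_k\asymp1$, and each derivative of $S_k$ is bounded.

Let $t\in(0,1]$ be rational and $x=1/(k+t)$. Applying \eqref{Yrec} with $y=t,\dots,t+k-1$ gives $Y(x)\asymp\Phi_k(t,Y(t))$. This shows first $Y\gg1$ and then $Y\ll1$ on $(0,1]$. The errors in \eqref{Yrec} may therefore be taken additive, and their total is
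\[
\ll\sum_{i=1}^k e^{-2v(k-i)}(i\den(t))^{-2}\ll\den(x)^{-2}.
\]
Thus
\begin{equation}\label{step}
Y(x)=\Phi_k(t,Y(t))+O(\den(x)^{-2}).
\end{equation}

Fix a compact interval $\Xi\subset(0,\infty)$ which contains the values of $Y$ and $S$ on $(0,1]$ and is mapped into itself by all $\Phi_k(t,\cdot)$. Given a word $\bk$ of length $n$, and given $x_n=t\in[0,1]$ and $\xi_n=\xi\in\Xi$, define
\[
x_{j-1}=\frac1{k_j+x_j},\qquad \xi_{j-1}=\Phi_{k_j}(x_j,\xi_j),\qquad \Phi_\bk(t,\xi)=\xi_0 .
\]
With $d_j=e^{-2vk_j}\beta(x_j)^{-2}$ and $Q(t,\xi)=\xi_1\cdots\xi_n$, induction gives
\begin{equation}\label{diff}
\Phi_\bk(t,\xi)-\Phi_\bk(t,\xi')=(-1)^n(\xi-\xi')\,\mathcal D_\bk,\qquad
\mathcal D_\bk=\frac{d_1\cdots d_n}{Q(t,\xi)Q(t,\xi')}.
\end{equation}

\begin{prop}\label{series}
\emph{(i)} We have $\mathcal D_\bk\asymp\delta(\bk)$ uniformly in $t,\xi,\xi'$. Moreover
\[
\delta(\bk)\ll q_\bk^{-2\theta},\qquad \delta(\bk\bl)\asymp\delta(\bk)\delta(\bl),\qquad \delta((k))\asymp e^{-2vk},
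\]
and $\tJ(r)^{-2}\asymp\delta(\bk)$ for both endpoints $r$ of $I_\bk$.

\emph{(ii)} For rational $x\in(0,1]$,
\begin{equation}\label{expansion}
Y(x)=S(x)+\sum_{|\bk|\ge1}g_\bk(x)+E(x).
\end{equation}
Here $g_\bk$ vanishes outside $I_\bk$, and on $I_\bk$ it is smooth with $g_\bk^{(m)}\ll\delta(\bk)q_\bk^{2m}$ for $m\ge0$. Further,
\begin{equation}\label{Ebound}
E(x)\ll\sum_{\bk:\,x\in I_\bk}\delta(\bk)\den(\gamma_\bk^{-1}(x))^{-2}\ll\den(x)^{-2\theta},
\end{equation}
where the sum includes the empty word.
\end{prop}

\begin{proof}
Since $\xi_{j-1}\xi_j=S_{k_j}(x_j)\xi_j+d_j$, the product $Q$ is a sum of monomials in the positive quantities $S_{k_j}(x_j)$, $d_j$ and $\xi$. Each of these occurs at most once in a monomial. The $t$-derivatives of positive order of $\log S_{k_j}(x_j)$ and $\log d_j$ are $O(\phi^{-2(n-j)})$, which is summable in $j$. So every derivative of a monomial is at most a constant times that monomial, and the same follows for $Q$. Hence all partial derivatives of positive order of $\log\mathcal D_\bk$ are bounded. In particular the order of magnitude of $\mathcal D_\bk$ depends only on $\bk$.

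Now take $t=1$, $\xi=Y(1)$ and $x=x_0=\gamma_\bk(1)$. By \eqref{step}, the numbers $Y(x_j)$ obey the recursion for $\xi_j$ after $S_{k_j}(x_j)$ and $d_j$ have been multiplied by a factor $\exp(O(\den(x_{j-1})^{-2}))$. This changes each monomial by a bounded factor, so $\prod_{j=1}^nY(x_j)\asymp Q$. Since $\sum_{j<n}(1/x_j-x_j)=\sum k_j+O(1)$,
\[
\tJ(x)=\prod_{j=0}^{n-1}\beta(x_j)Y(x_j)e^{v(1/x_j-x_j)}\asymp Q\,(d_1\cdots d_n)^{-1/2}.
\]
Thus $\mathcal D_\bk\asymp\delta(\bk)$. The three displayed relations in (i) follow from Theorem \ref{lower}, from the chain rule for $\partial_\xi\Phi_{\bk\bl}$, and from the case $n=1$. Finally $\gamma_\bk(0)=\gamma_\bl(1)$, where $\bl$ arises from $\bk$ by lowering the last digit by one and deleting it if it becomes zero. This proves (i).

For $n\ge1$ and $t\in(0,1]$ define
\[
g_\bk(\gamma_\bk(t))=\Phi_\bk(t,S(t))-\Phi_{\bk|n-1}(x_{n-1},S(x_{n-1})).
\]
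This is a difference \eqref{diff} for the word $\bk|n-1$, with
\[
\xi-\xi'=e^{-2vk_n}\big(\beta(t)^{-2}S(t)^{-1}-T(t)\big).
\]
So all its $t$-derivatives are $O(\delta(\bk))$, which gives the bounds for $g_\bk^{(m)}$.

For $x=\gamma_\bk(1)$ the sum in \eqref{expansion} telescopes, and $E(x)=Y(x)-\Phi_\bk(1,S(1))$. By \eqref{step} and \eqref{diff}, the quantity $\Phi_{\bk|j}(x_j,Y(x_j))$ changes by $O(\delta(\bk|j)\den(x_j)^{-2})$ when $j$ increases by one. Replacing $Y(1)$ by $S(1)$ at the end costs $O(\delta(\bk))$. This is the first bound in \eqref{Ebound}. The second follows from $\den(x)\asymp q_{\bk|j}\den(x_j)$, from (i), and from $\theta<1$.
\end{proof}

\subsection{Proof of Theorems \ref{main}, \ref{point} and \ref{var} assuming the technical lemmas}

\begin{proof}[Proof of the estimate in Theorem \ref{main}]
For irrational $x$ define $Y(x)$ by \eqref{expansion} with $E(x)=0$. The series converges, and its sum lies in $\Xi$. Since $\psi=\log Y+\log\beta-vx$, it suffices to estimate $Y(x)-Y(y)$.

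Let $d=y-x$. The function $S$ contributes $O(d)$, and $E$ contributes $O(q^{-2\theta})$. The words whose interval contains both $x$ and $y$ form a chain with $q_\bk^2\le1/d$. They contribute
\[
\ll d\sum q_\bk^{2-2\theta}\ll d^\theta.
\]
If $I_\bk$ contains exactly one of the two points, then it has an endpoint in $[x,y]$, so $q_\bk\ge q/2$. These words lie in two chains and contribute $\ll\sum q_\bk^{-2\theta}\ll q^{-2\theta}$. This proves the estimate, which in turn shows that our extension is continuous at irrationals.
\end{proof}

For the lower bounds we use jumps to limit the regularity at nearby points, as in Jaffard \cite{Ja}. By the estimate just proved, $h$ has one-sided limits at every rational $r>0$. Put $\Delta(r)=h(r-)-h(r+)$.

\begin{lem}\label{jump}
We have $\Delta(r)\asymp\tJ(r)^{-2}$ for rational $r\in(0,1)$. For each $N\ge1$, the sum of $\delta(\bk)$ over the words with digit sum $N$ is $\asymp1$.
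\end{lem}

\begin{proof}
The numbers $h(\frac N{N+1})=\log J(\frac1{N+1})-\log J(\frac1N)$ converge to $h(1-)$, so $h(1-)=v$ by \eqref{vol}. From $h(1/x)=-h(x)$ we get $\Delta(1)=2v$ and $\Delta(1/r)=\Delta(r)$. As $J$ is even and periodic, $h$ satisfies the three-term equation $h(x)=h(x+1)+h(x/(x+1))$, familiar from \cite{LZ}. Hence
\[
\Delta(r)=\Delta\Big(\frac1{1+r}\Big)+\Delta\Big(\frac r{1+r}\Big).
\]
In particular $\Delta(1/2)=v$. On nonempty words the two maps on the right act by prefixing a digit $1$ and by raising the first digit. So the sum of $\Delta(\gamma_\bk(1))$ over the words with digit sum $N$ equals $v$ for every $N\ge 1$.

At irrationals \eqref{Yrec} and \eqref{step} hold without error terms. By \eqref{Yrec}, the jump of $Y$ at $1/(k+1)$ is $e^{-2v(k-1)}$ times its jump at $1/2$. Every rational $r\in(0,1)$ has the form $\gamma_\bk(1/(k+1))$. Both $\gamma_\bk$ and $\Phi_\bk(t,\cdot)$ have orientation $(-1)^{|\bk|}$, so \eqref{diff} gives $\Delta(r)\asymp\delta(\bk)e^{-2vk}\asymp\tJ(r)^{-2}$. Both claims follow.
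\end{proof}

For a Fibonacci quotient $r$, Lemma \ref{jump} and Theorem \ref{lower} give $\Delta(r)\asymp|r-1/\phi|^\theta$. This proves \eqref{sharp} and completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{point}]
Let $\sigma_0$ be the lower limit in the theorem, and let $\alpha=[0;k_1,k_2,\dots]$. Write $\gamma_n,I_n,\delta_n,g_n$ for the objects attached to $(k_1,\dots,k_n)$. A polynomial approximation of order $\sigma$ forces $\Delta(p_n/q_n)\ll(q_nq_{n+1})^{-\sigma}$. So $\sigma(\alpha)\le\sigma_0$ by Lemma \ref{jump}.

Conversely, let $\sigma\in(0,\sigma_0)$ be a non-integer, so that $\delta_n\ll(q_nq_{n+1})^{-\sigma}$. We claim that
\begin{equation}\label{allr}
\tJ(r)^{-2}\ll|r-\alpha|^\sigma\qquad\text{for all rational } r\in(0,1].
\end{equation}
Take $n$ maximal with $r\in I_n$, and write $r=\gamma_n(t)$. Define $k$ by $t\in I_{(k)}$, with $k=0$ if $t=1$. Then $\tJ(r)^{-2}\ll\delta_ne^{-2vk}$.

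If $k\le k_{n+1}-2$, then $|r-\alpha|\gg((k+1)q_nq_{n+1})^{-1}$, and \eqref{allr} follows. Otherwise $\tJ(r)^{-2}\ll\delta_{n+1}$, and $|r-\alpha|$ is at least the distance from $\alpha$ to an endpoint of $I_{n+1}$. That distance is $\gg(q_{n+1}q_{n+2})^{-1}$, unless $k_{n+2}=1$ and the endpoint is $p_{n+2}/q_{n+2}$. In this last case it is $\asymp(q_{n+2}q_{n+3})^{-1}$, and $\delta_{n+1}\asymp\delta_{n+2}$. This proves \eqref{allr}.

Let $m=\lfloor\sigma\rfloor$, and let $\Pi_j$ be the Taylor polynomial of degree $m$ of $g_j$ at $\alpha$. Its coefficients are $O(q_j^{2m-2\sigma})$, so $\sum_j\Pi_j$ is a polynomial. Let $x$ be irrational, $d=|x-\alpha|$, and let $n$ be maximal with $x\in I_n$. The words whose interval contains exactly one of $x,\alpha$ form two chains. The first word of each has $\delta(\bk)\ll d^\sigma$ by \eqref{allr}. By Proposition \ref{series}(i), the sum of $\delta(\bk)$ over both chains is then $O(d^\sigma)$ as well. Moreover
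\[
g_j(x)-\Pi_j(x)\ll\delta_j(q_j^2d)^{m+1}\quad(j\le n),\qquad
\Pi_j(x)\ll\delta_j\max(1,q_j^2d)^m\quad(j>n).
\]
Since $q_n^2d\le1$, we conclude that
\[
Y(x)-S(x)-\sum_j\Pi_j(x)\ll d^\sigma+\sum_{q_j^2d\le1}q_j^{-2\sigma}(q_j^2d)^{m+1}+\sum_{q_j^2d>1}q_j^{-2\sigma}(q_j^2d)^m\ll d^\sigma .
\]
As $S$ and $h-\log Y$ are smooth, $\sigma(\alpha)\ge\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{var}]
Every open subinterval contains some $I_\bk$. The jumps in $I_\bk$ add up to $\gg\delta(\bk)\sum_\bl\delta(\bl)$, which is infinite by Lemma \ref{jump}.

Let $\kappa>1$. For a word of length $n$ and digit sum $N$, Proposition \ref{series}(i) gives both $\delta(\bk)\ll\lambda^{-2n}$ and $\delta(\bk)\le C^ne^{-2vN}$. A suitable geometric mean of the two yields $\delta(\bk)\ll e^{-\varepsilon N}$ with an absolute $\varepsilon>0$. By Lemma \ref{jump},
\[
\Sigma_n:=\sum_{|\bk|=n}\delta(\bk)^\kappa\ll\sum_{N\ge n}e^{-\varepsilon(\kappa-1)N},
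\]
and hence $\sum_n\Sigma_n^{1/\kappa}<\infty$.

The functions $g_\bk$ with $|\bk|=n$ live on disjoint intervals, and each has supremum and total variation $O(\delta(\bk))$. So their sum has $\kappa$-variation $O(\Sigma_n)$. By \eqref{Ebound} and Minkowski's inequality,
\[
(\Var_\kappa E)^{1/\kappa}\le2\Big(\sum_x|E(x)|^\kappa\Big)^{1/\kappa}\ll\sum_{n\ge0}\Big(\Sigma_n\sum_{t\in\mathbb{Q}\cap(0,1]}\den(t)^{-2\kappa}\Big)^{1/\kappa}<\infty .
\]
Since $\Var_\kappa^{1/\kappa}$ is a seminorm, \eqref{expansion} gives $\Var_\kappa Y<\infty$, and so $\Var_\kappa\psi<\infty$.
\end{proof}

\subsection{The technical proofs}\label{tech}

All numerical values in this section come from evaluating the displayed elementary expressions at finitely many points.

\subsubsection{Proof of Lemma \ref{analytic}}

\emph{The real axis.} Let $x\to0+$. By \eqref{int1}, on the line $\re z=1/6$ we have
\[
x\log F_x(z+x/2)=f(z)+x^2f_1(z,x),\qquad f(z)=2\int_{1/2}^z\log(2\sin\pi u)\,du,
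\]
where
\[
f_1(z,x)=\int_0^\infty\frac{\sinh((1-2z)t)}{\sinh t}\,\frac{xt/\sinh(xt)-1}{(xt)^2}\,dt .
\]
The function $f_1$ is smooth for $x\in[0,1]$, and it is bounded together with each of its derivatives. We have $f(1/6)=-v$, $f'(1/6)=0$, $f''(1/6)=2\pi\sqrt3$, and
\[
\frac d{dt}\re f(1/6+it)=-2\arctan(\sqrt3\tanh\pi t).
\]
Move $\Gamma$ to the vertical line through $1/6+x/2$. Laplace's method then shows that $\beta(x)$ has an asymptotic power series at $0$ with constant term $3^{1/4}/2$.

\emph{Exponential type.} Let $|\tau|\le1$ and $|\vartheta|\le\pi/2$. Move $\Gamma$ to the line $z=c_\tau-w$, $w=e^{i\vartheta/2}(1/4+i\eta)$, $\eta\in\mathbb{R}$. In \eqref{int2} choose the sign of $\eta$, and integrate over $t=e^{-i\vartheta/2}(u\pm i)$, $u\in\mathbb{R}$. There
\[
|e^{2wt}|\le e^{|u|/2},\qquad|\sinh t|\gg e^{0.7|u|},\qquad|\sinh\tau t|\gg|\tau|.
\]
So $\log|F(z)|\le(C-\pi|\eta|/2)/|\tau|$. Hence $\hb(s)\ll e^{C'|s|}$ for $\re s\ge0$.

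\emph{The imaginary axis.} Let $\tau=iy$ with $y>0$. By \eqref{prod} and \eqref{fe}, we have $F\ll|e^{\mp\pi i\Lambda_\tau}|$ in the closed upper left and lower right quadrants with vertex $c_\tau$. We may thus turn $\Gamma$ into the two rays $c_\tau-u$ and $c_\tau-iu$, $u\ge0$. Insert \eqref{prod} in the identity $F(c_\tau-w)^2=F(c_\tau-w)/F(c_\tau+w)$. The Gaussian factors cancel, and one pair of products cancels in absolute value. This leaves
\begin{align*}
|F(c_\tau-u)|&=\prod_{n\ge0}\frac{1+e^{-2\pi(n+1/2+u)/y}}{1+e^{-2\pi(n+1/2-u)/y}}\le\min\big(1,e^{-2\pi(u-1/2)/y}\big),\\
|F(c_\tau-iu)|&=\prod_{n\ge0}\frac{1+e^{-2\pi((n+1/2)y+u)}}{1+e^{-2\pi((n+1/2)y-u)}}\le\min\big(1,e^{-2\pi(u-y/2)}\big),
\end{align*}
where the inequalities use only the factor $n=0$. Integrating,
\[
|B(iy)|\le\frac{\sqrt3}2\Big(\frac12+\frac1{2\pi}\Big)\frac{1+y}{\sqrt y}\le0.571\,(y+1/y+2)^{1/2}.
\]
Here $|e^{vs}|=1$ and $|s+3|^2=(y+1/y)^2+5$. By the Cauchy--Schwarz inequality, $y+1/y+2\le\sqrt{9/5}\,|s+3|$. So $|\hb(s)|\le\frac23|s+3|^{1/2}$ on the imaginary axis.

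By the Phragm\'en--Lindel\"of principle in the two quadrants, $\hb(s)/\sqrt{s+3}$ is bounded for $\re s\ge0$. It is therefore bounded by $2/3$. Cauchy's estimates now show that each derivative of $\beta(x)$ grows at most like a power of $1/x$. An asymptotic power series of such a function may be differentiated term by term, so $\beta\in C^\infty[0,1]$. \qed

\subsubsection{Explicit bounds for the state integral}

Let $s_1,\dots,s_5$ be the numbers $2,\frac{13}6,\frac52,\frac{10}3,\frac{17}4$, and put
\[
\zeta=\frac{s-3}{s+3},\qquad \epsilon(s)=1.06\sqrt{s+3}\,\prod_{i=1}^5\frac{s-s_i}{s+s_i}.
\]

\begin{lem}\label{numeric}
On $[2,17/4]$ the function $\hb$ is increasing, with values in $[0.627,0.638]$. The function $\ell(s)=vs-\log\hb(s)$ satisfies $|\ell'-0.3145|\le0.004$ on $[2,10/3]$, and $|\ell'-0.3145|\le0.009$ on $[2,17/4]$. For $s\ge17/4$,
\begin{equation}\label{large}
0.637-\epsilon(s)\le\hb(s)\le0.633+0.03\,\zeta+\epsilon(s).
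\end{equation}
\end{lem}

\begin{proof}
We evaluate $B(a/b)$ by the method of Garoufalidis and Kashaev \cite{GK}. For $F=F_{a/b}$, \eqref{fe} gives $F(z+a)=4\sin^2(\pi bz)F(z)$. Therefore
\[
\int_\Gamma F(z)\,dz=\Big(\int_{\Gamma+a}-\int_\Gamma\Big)\frac{F(z)\,dz}{4\sin^2(\pi bz)-1}.
\]
With the vertex of $\Gamma$ close to $0$, the enclosed poles are $(k+1/6)/b$ and $(k+5/6)/b$ for $0\le k<ab$. The positive numbers $u_k=F((k+5/6)/b)$ have period $ab$ in $k$, and $F((k+1/6)/b)=1/u_{a+b-1-k}$. Summing the residues gives
\[
B(a/b)=\frac1{2\sqrt{ab}}\sum_{k=0}^{ab-1}\big(u_k^{-1}-u_k\big).
\]
The $u_k$ are determined by
\[
\frac{u_{k+a}}{u_k}=4\sin^2\frac{\pi(k+5/6)}b,\qquad
\frac{u_{k+b}}{u_k}=4\sin^2\frac{\pi(k+5/6)}a,\qquad
\prod_{i=0}^{a-1}\prod_{j=0}^{b-1}u_{i+j}=e^{-v}.
\]
Indeed, summing \eqref{int1} shows that the last product is $F_1(5/6)$. This equals $e^{-v}$ because $F_1(1)=1$ and $F_1'/F_1=2\pi(z-1)\cot\pi z$. For example, $B(1)=\sinh v$ and $B(2)=\sqrt3\sinh(v/2)$. With errors below $10^{-7}$ we find
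\[
\begin{array}{c|ccccc}
\tau&1&3/2&2&3&4\\ \hline
s_i&2&13/6&5/2&10/3&17/4\\
\zeta_i&-1/5&-5/31&-1/11&1/19&5/29\\
\hb(s_i)&0.6272364&0.6282917&0.6301925&0.6340042&0.6371276
\end{array}
\]

Let $\Pi(\zeta)=c_0+\dots+c_4\zeta^4$ interpolate the exact values. By Lagrange's formula,
\[
|c_0-0.6326|,\ |c_1-0.0265|\le10^{-4},\qquad|c_2+0.0019|\le2\cdot10^{-4},\qquad|c_3|,|c_4|\le0.002 .
\]
So $|\Pi|\le2/3$ on the unit disc, and $0.0253\le\Pi'\le0.0278$ on $[\zeta_1,\zeta_5]$. On $[0,1]$ the polynomial $\Pi$ is increasing and at most $0.633+0.03\zeta$. By Lemma \ref{analytic},
\[
|\hb-\Pi|\le1.06\,|s+3|^{1/2}\le2.6\,|1-\zeta|^{-1/2}\qquad(\re s\ge0).
\]
The left side vanishes at the $s_i$. Dividing by $\prod(s-s_i)/(s+s_i)$ and using the maximum principle gives $|\hb-\Pi|\le\epsilon(s)$ for $s\ge17/4$. This proves \eqref{large}.

Next let $\omega(\zeta)=\prod(\zeta-\zeta_i)$. Pairing $\zeta_1$ with $\zeta_5$ and $\zeta_3$ with $\zeta_4$ shows that
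\[
|\omega|\ge\frac{136}{145}\cdot\frac{200}{209}\cdot\frac{26}{31}>\frac34\qquad\text{on the unit circle}.
\]
Hence $\hb-\Pi=\omega\,\Omega\,(1-\zeta)^{-1/2}$ with $|\Omega|\le3.5$ in the disc. By the Schwarz--Pick lemma, $|\Omega'|\le3.5/(1-|\zeta|^2)$. So on $[\zeta_1,\zeta_5]$,
\[
\Big|\frac{d\hb}{d\zeta}-\Pi'\Big|\le\frac{3.5}{\sqrt{1-\zeta}}\big(|\omega'|+1.7\,|\omega|\big).
\]
The cubic $\omega''$ vanishes near $-0.158$, $-0.059$ and $0.081$, where $|\omega'|$ is less than $0.0003$, $0.0005$ and $0.0012$. At $\zeta_1,\zeta_4,\zeta_5$ it is less than $0.0004$, $0.001$ and $0.004$. We bound $|\omega|$ by $\max|\omega'|$ times the distance to the nearest node, and use $d\zeta/ds=(1-\zeta)^2/6$. This yields
\[
\begin{array}{c|cccc}
s&|\omega'|\le&|\omega|\le&d\hb/d\zeta&\hb'/\hb\\ \hline
{[2,10/3]}&0.001&0.000072&[0.021,0.032]&[0.0049,0.0123]\\
{[10/3,17/4]}&0.004&0.00024&[0.008,0.045]&[0.001,0.011]
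\end{array}
\]
Since $\ell'=v-\hb'/\hb$, the lemma follows.
\end{proof}

\subsubsection{Proof of Lemma \ref{three}}

\emph{A reciprocity formula.} For rational $r$ put
\[
K(r)=-\frac2{\sqrt3}\sum_{N=0}^{\den(r)-1}P_N(r)^2\sin(2\pi(N+1)r).
\]
Then $K$ has period $1$, and $|K|\le2J$. We show that for $x=a/b>0$,
\begin{equation}\label{recip}
J(x)=x^{-3/2}\big(A(x)J(1/x)+B(x)K(1/x)\big)+R(x),\qquad|R(x)|\le\frac1{2\pi x}.
\end{equation}
Let $F=F_x$, put the vertex of $\Gamma$ in $(0,1/b)$, and let
\[
G(z)=\sum_{M=0}^{a-1}P_M(1/x)^2\cot\frac{\pi(z+M)}x .
\]
Between $\Gamma$ and $\Gamma+1$, the poles of $FG$ are the points $z=k/b$ with $1\le k\le b$. Each of them can be written uniquely as $z=(N+1)x-M$ with $0\le M<a$, and $N$ then runs through $0,\dots,b-1$. By \eqref{fe},
\[
F(z)P_M(1/x)^2=F(z+M)=xP_N(x)^2.
\]
So the residues add up to $x^2J(x)/\pi$. With $u=z/x$, we obtain
\[
2ix^2J(x)=\int_\Gamma F(z)\Theta(u)\,dz,\qquad\Theta(u)=4\sin^2(\pi u)\,G(z+1)-G(z).
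\]
The poles of $\Theta$ at $u\equiv-M/x \pmod 1$ cancel for $1\le M<a$. Thus $\Theta(u)+\cot\pi u$ is entire, has period $1$, and is real on the real axis. As $\im u\to+\infty$ we have $\cot\pi u=-i(1+2e(u)+\cdots)$, and hence
\[
\Theta(u)+\cot\pi u=iJ(1/x)e(-u)-i\Big(J(1/x)+1-2\sum_MP_M(1/x)^2e\Big(\frac{M+1}x\Big)\Big)+o(1).
\]
So this function is a real trigonometric polynomial of degree one, namely
\[
\Theta(u)+\cot\pi u=2J(1/x)\sin2\pi u+\sqrt3\,K(1/x).
\]
This gives \eqref{recip} with $R(x)=-(2ix^2)^{-1}\int_\Gamma F(z)\cot(\pi z/x)\,dz$. Move the contour to $\re z=x/2$. By \eqref{fe} we have $|F(x/2+it)|=1/(2\cosh(\pi t/x))$, while the cotangent has modulus $|\tanh(\pi t/x)|$. The bound for $R$ follows.

\emph{The recursion.} Write $J^*(r)=(J(r)-R(r))/\den(r)^{3/2}$. For $x=a/b<1$, the last two terms of the sum defining $J$ give
\[
J(x)\ge b^2\big(1+(2\pi x)^{-2}\big)\ge \frac{b^2}{\pi x}.
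\]
The resulting bound also holds for $x=1$. Hence
\begin{equation}\label{rel}
|J^*(a/b)/\tJ(a/b)-1|\le1/(2b^2)\qquad(a\le b).
\end{equation}
Apply \eqref{recip} to $a/b$ and $a/c$, and eliminate $K(b/a)=K(c/a)$. This gives
\begin{equation}\label{elim}
B(a/b)J^*(a/c)=B(a/c)J^*(a/b)+D(a/b)\tJ(b/a),
\end{equation}
where $D(x)=B(x)A(\frac x{1+x})-A(x)B(\frac x{1+x})$.

We claim that the real analytic function $D_0(x)=D(x)-B(1+x)$ vanishes identically. Take $a=N$, $b=N+1$, and subtract from \eqref{elim} the same relation with $a,b$ interchanged. Since $\tJ(a/c)=\tJ(b/c)$,
\[
D_0\Big(\frac N{N+1}\Big)\tJ\Big(\frac1N\Big)-D_0\Big(\frac{N+1}N\Big)\tJ\Big(\frac1{N+1}\Big)=O(1).
\]
Suppose $D_0$ had finite order $m\ge0$ at $1$. As $\tJ(1/N)$ grows exponentially, we would get $\tJ(\frac1{N+1})/\tJ(\frac1N)\to(-1)^m$, contradicting \eqref{vol}. So $D(a/b)=B(b/c)$.

By Lemmas \ref{analytic} and \ref{numeric}, $B$ is positive on $[1,4]$ and near $\infty$. Suppose it has a zero, let $y_0$ be the largest one, and let $b/a\to y_0$. Then $B(a/c)>0$ and $B(b/c)\gg1$, so the right side of \eqref{elim} is $\gg\tJ(b/a)$. By \eqref{recip} we have $J^*(a/c)\ll_{y_0}\tJ(b/a)$. This contradicts $B(a/b)\to0$. So $B>0$ on $(0,\infty)$. Now \eqref{rel} and \eqref{elim} give the recursion for $a\le b$, and the recursion is symmetric in $a,b$.

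\emph{The golden ratio.} This step is a residue computation of the kind used for the trace formula in \cite{GRW}. Let $x=1/\phi$ and $F=F_x$. The identity $D(\phi)=B(\phi^2)$ says that
\[
\frac{B(\phi^2)}{B(\phi)}=A(x)-A(1/x)=\frac1{i\sqrt x}\int_\Gamma F(z)\Big(\sin\frac{2\pi z}x-\sin2\pi z\Big)dz .
\]
Since $1+1/x=x^{-2}$, \eqref{fe} shows that the integrand equals
\[
\tfrac12\big(F(z+1)-F(z+x)\big)\cot(\pi z/x^2).
\]
The cotangent has period $x^2=1-x$. With the vertex of $\Gamma$ close to $0$, the integral is therefore
\[
\frac12\Big(\int_{\Gamma+1}-\int_{\Gamma+x}\Big)F(z)\cot\frac{\pi(z-1)}{x^2}\,dz=ix^2F(1)=ix,
\]
the only enclosed pole being $z=1$. Hence $B(\phi^2)/B(\phi)=\sqrt x$. \qed

\subsubsection{Proof of Lemma \ref{weights}}

\emph{The range $1\le y\le3$.} Let $\mu=U(\phi)=1-\lambda^{-2}=0.535687\ldots$ and
\[
L(y)=\mu\log\frac{U(y)}\mu+(1-\mu)\log\frac{V(y)}{1-\mu}.
\]
Then $L(\phi)=0$, and $U+V\ge e^L\ge1+L$ by convexity. We differentiate $L$ using $\log B(y)=-\ell(y+1/y)$. The values of $\ell'$ that come from $B(y)$, $B(1+y)$ and $B(1+1/y)$ appear with the coefficients
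\[
1-y^{-2},\qquad-\mu\big(1-(1+y)^{-2}\big),\qquad(1-\mu)\big(y^{-2}-(1+y)^{-2}\big).
\]
Their arguments lie in $[2,10/3]$ for $y\le2$, and in $[2,17/4]$ for $y\le3$. Replacing $\ell'$ by $0.3145$ turns $L'$ into
\[
L_0(y)=0.3145\Big(1-\mu-\frac\mu{y^2}+\frac{2\mu-1}{(1+y)^2}\Big)+\theta\Big(\frac\mu y-\frac1{1+y}\Big).
\]
On $[1,3]$ we have $y^2/(1+y)^3\le4/27$ and $y^2/(1+y)^2\ge3y/16$. Therefore
\[
y^2L_0'(y)\ge0.336/y+0.149\,y-0.434>0.
\]
Also $L_0(\phi)=0.04438\ldots$ and $L_0(2)>0.0541$.

The absolute values of the three coefficients add up to $1+\mu-\mu y^{-2}-(1+y)^{-2}$. This is less than $1.19$ for $y\le\phi$, less than $1.3$ for $y\le2$, and always less than $1.54$. So Lemma \ref{numeric} gives
\[
L'\le0.0492\ \text{ on }[1,\phi],\qquad L'\ge0.039\ge0.101/y^2\ \text{ on }[\phi,3].
\]
Integration proves both bounds for $U+V$ in this range. In the same way, on $[1,\phi]$,
\[
(\log U)'\ge\frac{\theta-1.5\cdot0.3145}{y(1+y)}-0.008>0.
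\]
Thus $U\ge U(1)=2^{-\theta}B(2)/B(1)=0.4919\ldots$ there.

\emph{The range $y\ge3$.} It suffices to show that $U+V\ge1.063$. Since $\beta(1+1/y)\ge0.627$,
\[
U(y)+V(y)\ge\frac{U_0(y)\beta(1+y)+0.627\,V_0(y)}{\beta(y)},
\]
where
\[
U_0(y)=e^{-v+v/(y(1+y))}\Big(\frac y{1+y}\Big)^\theta,\qquad V_0(y)=e^{-v+vy^2/(1+y)}(1+y)^{-\theta}.
\]
In this range $U_0$ is increasing and $(\log V_0)'>0.1$. The functions $\zeta$ and $\epsilon$ increase for $s\ge17/4$. So on each interval below we may evaluate $U_0,V_0$ at the left endpoint and the bounds of Lemma \ref{numeric} at the right endpoint. In the last two rows we use only that $\beta(1+y)>0$.
\[
\begin{array}{c|ccccc}
y&U_0\ge&V_0\ge&\beta(1+y)\ge&\beta(y)\le&U+V\ge\\ \hline
{[3,4]}&0.591&0.495&0.632&0.638&1.07\\
{[4,6]}&0.615&0.564&0.591&0.662&1.08\\
{[6,8]}&0.645&0.808&0.497&0.733&1.12\\
{[8,10]}&0.66&1.24&0.35&0.856&1.17\\
{[10,12]}&0.66&2.01&0&1.02&1.23\\
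{[12,14]}&0.66&3.35&0&1.21&1.73
\end{array}
\]
For $y\ge14$, Lemma \ref{analytic} gives $V(y)\ge0.627\,V_0(y)/(\frac23\sqrt{y+4})$. This bound is increasing in $y$ and exceeds $1.2$ at $y=14$. \qed

\end{document}
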